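\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\supp}{supp}

\title{Approximate stabilizers and the idempotent theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the Cohen--Host idempotent theorem, an integer-valued function in the Fourier--Stieltjes algebra of a locally compact group is a finite signed sum of indicator functions of cosets. How many cosets are needed if the norm of the function is at most $M$?

We show that $2^{O(M^3)}$ cosets suffice, in every group. Exponentially many can be necessary. The earlier bounds were triply exponential for finite groups and $\exp(M^{4+o(1)})$ for finite abelian groups.

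The proof studies the approximate stabilizers of two vectors in a Hilbert space. It needs no Freiman-type theorem and no invariant measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{cohen}, Cohen described the idempotent measures on a locally compact abelian group: their Fourier transforms are finite signed sums of indicator functions of open cosets. Host \cite{host} extended this to every locally compact group $G$. There the Fourier transforms of measures are replaced by the \emph{Fourier--Stieltjes algebra} $B(G)$, which consists of the matrix coefficients of unitary representations.

Neither theorem bounds the number of cosets, and for a finite group both are empty. The \emph{quantitative idempotent problem}, first studied by Green and Sanders \cite{gs}, asks for a bound that depends only on the norm $M$ of the function. Intervals in $\Z$ show that such a bound must be at least exponential in $M$. Sanders obtained a singly exponential bound for finite abelian groups \cite{san20}, but only a triply exponential one for general finite groups \cite{san21}.

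This paper proves a singly exponential bound for all groups.

\begin{thm}\label{thm:main}
Let $G$ be a locally compact group and let $M\geq 1$. Suppose that $F\in B(G)$ is integer-valued and $\|F\|_{B(G)}\leq M$. Then there are open subgroups $H_i$, elements $g_i$, and signs such that
\[
F=\sum_{i=1}^{L}\pm 1_{g_iH_i},\qquad L\leq 2^{750M^3}.
\]
If $F$ has finite support, then the subgroups $H_i$ may be taken to be finite.
\end{thm}

Thus the optimal bound is exponential in a power of $M$. We do not determine that power, which lies between $1$ and $3$.

\subsection*{Overview of the problem and the method}

The case $M=1$ is classical, and it shows why group actions are relevant.

\begin{prop}\label{prop:toy}
If $A\subseteq G$ and $\|1_A\|_{B(G)}=1$, then $A$ is a coset of a subgroup.
\end{prop}

\begin{proof}
Write $1_A(g)=\langle\pi(g)v,u\rangle$ with unit vectors $u$ and $v$. Then $g\in A$ exactly when $\pi(g)v=u$. The elements that carry $v$ to $u$ form a coset of the stabilizer of $v$.
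\end{proof}

For larger $M$, we only know that the support of $F$ moves $v$ to vectors that correlate with $u$. Murphy \cite{murphy} made the same relaxation for a group acting on a set. His idea is to replace the stabilizer by a family of approximate stabilizers, called \emph{symmetry sets}. He proves a weak closure property and then iterates. Since a monotone quantity is bounded, the iteration stalls, and at that point there is group structure.

We also use symmetry sets, with the vectors $u$ and $v$ in place of a set. By integrality, a symmetry set of $v$ at a level close to $1$ lies in the \emph{exact} stabilizer of $F$. The argument has three steps.

First, if the support of $F$ is covered by few cosets of the left and right stabilizers of $F$, then we are done. Otherwise, weak closure gives two large sets whose product often lies in the support.

Second, we refine these sets until the refinement stalls. Averaging $F$ over either of the resulting sets then gives a function that is almost integer-valued.

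Third, we split $F$ into such an average and a remainder, and repeat on both parts. The distance to the integers can double when we pass to the remainder. However, if we choose correctly between averaging on the left and on the right, the norm of the remainder drops by $1/4$. So only $O(M)$ doublings occur.

\subsection*{Related work}

For locally compact abelian groups, Green and Sanders \cite{gs} proved that $L\leq\exp\exp(O(M^4))$. Sanders improved this to $\exp(M^{4+o(1)})$ for finite abelian groups \cite{san20}, and to $\exp(M^{3+o(1)})$ for $\F_2^n$ \cite{san19}. For general finite groups his first bound was of iterated tower type \cite{san11}, and his second was $\exp\exp\exp(O(M^2))$ \cite{san21}. These proofs rest on Freiman-type theorems. We know of no earlier bound for arbitrary infinite groups.

Several ingredients of our proof come from elsewhere. Working with almost integer-valued functions is due to Green and Sanders. The Chebyshev polynomial argument in Proposition~\ref{prop:closure} goes back to M\'ela \cite{mela}, and it was brought to this problem in the papers just cited. Good sets were introduced by Malliaris and Shelah \cite{ms}, and Proposition~\ref{prop:good} is a form of the margin bound from learning theory.

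The closest technique is that of Goh and Hatami \cite{gh}. They average the columns of an almost integer-valued matrix over a good set and subtract the average, which lowers the square of a factorization norm by a constant. Beke, Goh, Hatami, Jaffe and Naylor \cite{bghjn} then proved an idempotent theorem for Schur multipliers, with a bound exponential in a power of the norm. The pieces in these decompositions are block matrices, which need not be translation invariant.

We add two things to that technique. Proposition~\ref{prop:separated} is a stopping rule that produces cosets in any group. Proposition~\ref{prop:split} makes the two-sided choice, which lowers the norm itself by a constant, rather than its square.

\subsection*{Organization}

\begin{itemize}
\item Section~\ref{sec:background} recalls the Fourier--Stieltjes algebra and sets up a class of almost integer-valued functions.
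\item Section~\ref{sec:comb} develops symmetry sets, weak closure and good sets for these functions.
\item Section~\ref{sec:main} proves a stable form of Theorem~\ref{thm:main}.
\item Section~\ref{sec:apps} gives applications and discusses sharpness.
\end{itemize}

\subsection*{Notation}

The symbol $\E_{y\in Y}$ denotes the uniform average over a finite non-empty set $Y$. For a function $F$ on $G$, we put $\check F(x)=F(x^{-1})$ and $\supp F=\{x\colon F(x)\neq0\}$. A group with no specified topology is discrete.

\section{Background}\label{sec:background}

\subsection{The Fourier--Stieltjes algebra}

A function $f$ belongs to $B(G)$ if
\begin{equation}\label{eq:coef}
f(x)=\langle\pi(x)v,u\rangle
\end{equation}
for a continuous unitary representation $\pi$ and vectors $u,v$. Its norm is the least possible value of $\|u\|\|v\|$; the minimum is attained \cite{eymard}. Hence $\|f\|_\infty\leq\|f\|_{B(G)}$, and the norm is unchanged by translations and by $f\mapsto\check f$.

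We only need real-valued $f$. Taking the real part of the inner product, we may assume that $\pi$ is an orthogonal representation on a real Hilbert space. Conversely, any such representation can be complexified. From now on all Hilbert spaces are real.

\begin{ex}[Abelian groups]\label{ex:abelian}
If $G$ is abelian, then $B(G)$ consists of the Fourier transforms of finite measures on the dual group, with the total variation norm. If $G$ is also finite, the norm of $f$ is the sum of the absolute values of its Fourier coefficients.
\end{ex}

\begin{ex}[Cosets]\label{ex:coset}
Let $H$ be an open subgroup. Take $\pi$ to be the permutation representation on $\ell^2(G/H)$, and let $v$ and $u$ be the point masses at $H$ and $gH$. Then \eqref{eq:coef} is $1_{gH}$, which therefore has norm $1$.
\end{ex}

\subsection{Approximable functions}

\begin{defn}
A function $F\colon G\to\Z$ is \emph{$(m,\eta)$-approximable} if there is a real-valued $f\in B(G)$ such that
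\[
\|f\|_{B(G)}\leq m\qquad\text{and}\qquad\|f-F\|_\infty\leq\eta.
\]
A \emph{model} for $F$ is a choice of such an $f$, together with a factorization \eqref{eq:coef} in which $\|u\|^2\leq m$ and $\|v\|^2\leq m$.
\end{defn}

A model always exists, by rescaling $u$ and $v$. We will always have $\eta\leq1/4$. Then $\|F\|_\infty\leq m+1/4$, and $m\geq3/4$ unless $F=0$.

Since $\check f(x)=\langle\pi(x)u,v\rangle$, exchanging $u$ and $v$ gives a model for $\check F$. We use this to turn statements about right translation into statements about left translation.

The \emph{length} $\ell(F)$ is the least $L$ such that $F$ is a signed sum of $L$ indicator functions of cosets of open subgroups. It is subadditive. Left and right cosets need not be distinguished, because $Kg=g(g^{-1}Kg)$.

\section{Combinatorics of integer-valued coefficients}\label{sec:comb}

Throughout this section, $F$ is $(m,\eta)$-approximable with $\eta\leq1/4$, and a model is fixed. The \emph{right} and \emph{left stabilizers} of $F$ are the subgroups
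\begin{align*}
H&=\{h\in G\colon F(xh)=F(x)\text{ for all }x\},\\
K&=\{k\in G\colon F(kx)=F(x)\text{ for all }x\}.
\end{align*}
Note that $K$ is the right stabilizer of $\check F$.

\subsection{Symmetry sets}

For $0<\alpha\leq1$, define
\[
\sym_\alpha(v)=\{g\in G\colon\langle\pi(g)v,v\rangle\geq\alpha\|v\|^2\}.
\]
If $v$ is the indicator function of a finite set in a permutation representation, this is the symmetry set of \cite[Section 3.2]{murphy}.

\begin{prop}[Approximate symmetries are exact]\label{prop:exact}
If $g\notin H$, then
\begin{equation}\label{eq:exact}
\|\pi(g)v-v\|^2\geq\frac1{4m}.
\end{equation}
Consequently $\sym_\alpha(v)\subseteq H$ for $\alpha>1-1/(8m^2)$, and both $H$ and $K$ are open.
\end{prop}

\begin{proof}
Choose $x$ with $F(xg)\neq F(x)$. Then
\[
\frac12\leq|f(xg)-f(x)|=|\langle\pi(g)v-v,\pi(x)^{-1}u\rangle|\leq\sqrt m\,\|\pi(g)v-v\|,
\]
which is \eqref{eq:exact}. Every $g\in\sym_\alpha(v)$ satisfies $\|\pi(g)v-v\|^2\leq2(1-\alpha)m$, and this gives the inclusion. By \eqref{eq:exact} and continuity, $H$ contains a neighbourhood of the identity, so it is open. The same argument applied to $\check F$ shows that $K$ is open.
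\end{proof}

The next identity resembles the second moment computation behind the closure property in \cite[Section 3.2.1]{murphy}. It says that averaging over $Y$ shortens $v$, unless $Y^{-1}Y$ consists mostly of approximate symmetries.

\begin{prop}\label{prop:variance}
Let $Y\subseteq G$ be finite and non-empty, and put $w=\E_{y\in Y}\pi(y)v$. Then
\begin{equation}\label{eq:variance}
\|v\|^2-\|w\|^2=\E_{y\in Y}\|\pi(y)v-w\|^2=\frac12\,\E_{y,y'\in Y}\|\pi(y^{-1}y')v-v\|^2.
\end{equation}
If $|Y|\geq2$ and the cosets $yH$ with $y\in Y$ are distinct, then this quantity is at least $1/(16m)$.
\end{prop}

\begin{proof}
The identities follow by expanding the squares. Under the extra hypothesis, at least half of the pairs $(y,y')$ have $y^{-1}y'\notin H$, and \eqref{eq:exact} applies to each of them.
\end{proof}

\subsection{Separated sets}

The last hypothesis of Proposition~\ref{prop:variance} will be needed on both sides.

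\begin{defn}
A set $S\subseteq\supp F$ is \emph{separated} if $sH\neq s'H$ and $Ks\neq Ks'$ for all distinct $s,s'\in S$.
\end{defn}

\begin{prop}[Covering by cosets]\label{prop:separated}
Let $N\geq1$. If every separated set has fewer than $N$ elements, then
\[
\ell(F)\leq3N^2\|F\|_\infty.
\]
If $F$ has finite support, then only finite subgroups are needed.
\end{prop}

\begin{proof}
We may assume that $F\neq0$. Let $S$ be a maximal separated set. By maximality, $\supp F\subseteq SH\cup KS$. The cosets $sH$ are disjoint, and so are the cosets $Ks$. Since $F$ is constant on each of these cosets, inclusion--exclusion gives
\[
F=\sum_{s\in S}F(s)1_{sH}+\sum_{s\in S}F(s)1_{Ks}-\sum_{s,s'\in S}F(s)1_{sH\cap Ks'}.
\]
Each set $sH\cap Ks'$ is either empty or a coset of an open subgroup. There are at most $3N^2$ terms, and their coefficients are integers bounded by $\|F\|_\infty$.

Finally, $sH$ and $Ks$ lie in $\supp F$ for $s\in S$. So $H$ and $K$ are finite when the support is.
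\end{proof}

\subsection{Weak closure}

A coset is closed under the operation $(a,b,c)\mapsto ab^{-1}c$. The support of $F$ retains a statistical version of this property, relative to any finite subset on which $F$ has one sign.

\begin{prop}[Weak closure of the support]\label{prop:closure}
Let $M\geq\max(m,1)$ and suppose that $\eta\leq2^{-10M}$. Let $S$ be a finite non-empty set on which $F$ is either always positive or always negative. Then there is $g\in G$ such that
\[
|\{(a,b)\in S\times S\colon F(agb)\neq0\}|\geq2^{-10M}|S|^2.
\]
\end{prop}

\begin{proof}
Let $T=\E_{s\in S}\pi(s)$, so that $\|T\|\leq1$. For $j\geq0$ put
\[
\beta_j=\langle T(T^*T)^jv,u\rangle=\E\,f(s_0s_1^{-1}s_2\cdots s_{2j-1}^{-1}s_{2j}),
\]
where the $s_i$ are independent and uniform in $S$. The hypothesis on signs gives $|\beta_0|\geq3/4$.

Choose an odd integer $r$ with $4M\leq r\leq6M$. Write the Chebyshev polynomial of degree $r$ as
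\[
t\,q(t^2)=\sum_{j\geq0}c_jt^{2j+1}.
\]
It is bounded by $1$ on $[-1,1]$, and $|c_0|=r$. Its coefficients alternate in sign, so evaluating at $t=\sqrt{-1}$ gives
\[
\sum_j|c_j|\leq(1+\sqrt2)^r\leq3^{6M}\leq2^{10M}.
\]

Let $R=Tq(T^*T)$. Then $R^*R=T^*T\,q(T^*T)^2$, so $\|R\|\leq1$ by the spectral theorem. Therefore
\[
\Bigl|\sum_jc_j\beta_j\Bigr|=|\langle Rv,u\rangle|\leq M.
\]
On the other hand, $|c_0\beta_0|\geq3M$. Hence $\sum_{j\geq1}|c_j||\beta_j|\geq2M$, and some $j\geq1$ has $|\beta_j|\geq2M\cdot2^{-10M}$.

For this $j$, let $\rho$ be the probability that $F(s_0s_1^{-1}\cdots s_{2j})\neq0$. We have $|f|\leq M$ everywhere, and $|f|\leq\eta$ outside $\supp F$. Thus $|\beta_j|\leq M\rho+\eta$, which gives $\rho\geq2^{-10M}$. By averaging, the same lower bound holds for some fixed choice of $s_1,\dots,s_{2j-1}$. Take $g=s_1^{-1}s_2\cdots s_{2j-1}^{-1}$.
\end{proof}

\subsection{Good sets}

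We now look for sets over which $F$ can be averaged with little loss of integrality.

\begin{defn}
Let $0<\epsilon<1/2$. A finite non-empty set $Y\subseteq G$ is \emph{$\epsilon$-good for $F$} if, for every $x\in G$, there is an integer $F_Y(x)$ such that $F(xy)=F_Y(x)$ for all but at most $\epsilon|Y|$ elements $y\in Y$.
\end{defn}

The integer $F_Y(x)$ is unique. If $w=\E_{y\in Y}\pi(y)v$, then $\langle\pi(x)w,u\rangle=\E_{y\in Y}f(xy)$, and so
\begin{equation}\label{eq:round}
|\langle\pi(x)w,u\rangle-F_Y(x)|\leq\eta+2\epsilon\|F\|_\infty\qquad\text{for all }x\in G.
\end{equation}

\begin{prop}[Existence of good sets]\label{prop:good}
Let $0<\epsilon<1/2$. Every finite non-empty set $Y_0\subseteq G$ contains a set $Y$ that is $\epsilon$-good for $F$ and satisfies
\[
|Y|\geq(\epsilon/2)^{16m^2}|Y_0|.
\]
\end{prop}

\begin{proof}
For a probability measure $\nu$ on a finite set, let $w_\nu=\sum_y\nu(y)\pi(y)v$. Define the \emph{spread} of a finite non-empty set $Y$ by
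\[
\sigma(Y)=\max_\nu\sum_y\nu(y)\|\pi(y)v-w_\nu\|^2=\max_\nu\bigl(\|v\|^2-\|w_\nu\|^2\bigr),
\]
where $\nu$ ranges over the probability measures on $Y$. Then $0\leq\sigma(Y)\leq m$.

Suppose that $Y$ is not $\epsilon$-good, and let $x$ be an element for which the definition fails. Let $t$ be an integer median of the values $F(xy)$ with $y\in Y$. More than $\epsilon|Y|$ of these values differ from $t$, so more than $\epsilon|Y|/2$ of them lie strictly on one side of $t$. Separating those from the rest gives a partition $Y=Y_-\cup Y_+$ such that $|Y_\pm|\geq\epsilon|Y|/2$ and
\[
F(xy_+)\geq F(xy_-)+1\qquad\text{for all }y_+\in Y_+,\ y_-\in Y_-.
\]

Let $\nu_\pm$ attain $\sigma(Y_\pm)$, and let $w_\pm$ be the corresponding means. Then
\[
\langle w_+-w_-,\pi(x)^{-1}u\rangle\geq1-2\eta\geq\frac12,
\]
so $\|w_+-w_-\|^2\geq1/(4m)$. We test $\sigma(Y)$ on the measure $(\nu_-+\nu_+)/2$. The parallelogram law gives
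\[
\sigma(Y)\geq\frac{\sigma(Y_-)+\sigma(Y_+)}2+\frac{\|w_+-w_-\|^2}4
\geq\min\bigl(\sigma(Y_-),\sigma(Y_+)\bigr)+\frac1{16m}.
\]

Starting from $Y_0$, we repeatedly pass to the part with smaller spread. This can be done at most $16m^2$ times, so we reach a good set. Each step keeps a proportion at least $\epsilon/2$ of the elements.
\end{proof}

\section{The quantitative idempotent theorem}\label{sec:main}

Theorem~\ref{thm:main} is the case $F\in B(G)$ of the following stable version.

\begin{thm}\label{thm:stable}
Let $G$ be a locally compact group and let $M\geq1$. If $F\colon G\to\Z$ is $(M,2^{-15M})$-approximable, then
\[
\ell(F)\leq2^{750M^3}.
\]
If $F$ has finite support, then only finite subgroups are needed.
\end{thm}

\subsection{Preliminaries}

For the rest of this section, fix $M\geq1$ and set
\[
\beta=2^{-10M},\qquad\epsilon=2^{-21M},\qquad N=2^{370M^3}.
\]
If $m\leq M$ and $\eta\leq\beta$, then an $(m,\eta)$-approximable function has $2\|F\|_\infty\leq3M$. Hence the right side of \eqref{eq:round} is at most $\eta+3M\epsilon$, which is less than $1/2$.

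\begin{defn}\label{def:split}
Let $F$ be $(m,\eta)$-approximable. We say that $F$ \emph{splits} if $F=F_1+F_2$, where
\begin{enumerate}
\item $F_1$ is $(m_1,\eta+3M\epsilon)$-approximable and $F_2$ is $(m_2,2\eta+3M\epsilon)$-approximable,
\item $m_1,m_2\geq1/4$ and $m_1^2+m_2^2\leq m^2$,
\item $m_2\leq m-1/4$,
\item $F_1$ and $F_2$ have finite support if $F$ does.
\end{enumerate}
\end{defn}

Clearly $F$ splits if and only if $\check F$ does. Our first lemma obtains a splitting from a good set whose average is not too short.

\begin{lem}\label{lem:split}
Let $F\neq0$ be $(m,\eta)$-approximable, with $m\leq M$ and $\eta\leq\beta$, and fix a model. Let $Y$ be $\epsilon$-good for $F$. Suppose that $|Y|\geq2$, that the cosets $yH$ with $y\in Y$ are distinct, and that $w=\E_{y\in Y}\pi(y)v$ satisfies $\|w\|^2\geq1/2$. Then $F$ splits.
\end{lem}

\begin{proof}
By \eqref{eq:variance}, there is $y_0\in Y$ with $\|\pi(y_0)v-w\|^2\leq\|v\|^2-\|w\|^2$. Put
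\[
v_1=\pi(y_0)^{-1}w,\qquad v_2=v-v_1,
\]
and
\[
F_1(x)=F_Y(xy_0^{-1}),\qquad F_2=F-F_1.
\]
Let $f_i(x)=\langle\pi(x)v_i,u\rangle$. By \eqref{eq:round}, we have $\|f_1-F_1\|_\infty\leq\eta+3M\epsilon$. Since $f_2=f-f_1$, we also have $\|f_2-F_2\|_\infty\leq2\eta+3M\epsilon$.

Define $m_1,m_2\geq0$ by
\[
m_1^2=m\|w\|^2,\qquad m_2^2=m\bigl(\|v\|^2-\|w\|^2\bigr).
\]
Then $\|f_i\|_{B(G)}\leq\|u\|\|v_i\|\leq m_i$, which proves (1).

We have $m_1^2+m_2^2\leq m^2$ and $m_1^2\geq m/2\geq3/8$. Proposition~\ref{prop:variance} gives $m_2^2\geq1/16$. This proves (2). Next,
\[
m_2^2\leq m^2-m/2\leq(m-1/4)^2,
\]
which proves (3). Finally, $\supp F_Y\subseteq(\supp F)Y^{-1}$, which proves (4).
\end{proof}

A given good set may have a very short average. Weak closure lets us find a good set on each side such that the two averages have a large inner product. They cannot then both be short.

\begin{prop}[Two-sided splitting]\label{prop:split}
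Let $F$ be $(m,\eta)$-approximable, with $m\leq M$ and $\eta\leq\beta$. If $F$ has a separated set with at least $N$ elements, then $F$ splits.
\end{prop}

\begin{proof}
Fix a model. We may pass to a finite separated set $S$ of size $n\geq N/2$ on which $F$ has constant sign. By Proposition~\ref{prop:closure}, there is $g\in G$ such that $F(xy)\neq0$ for at least $\beta n^2$ pairs $(x,y)\in S\times gS$.

Let $Y_0$ be the set of $y\in gS$ such that $F(xy)\neq0$ for at least $\beta n/2$ elements $x\in S$. The other elements of $gS$ account for at most $\beta n^2/2$ pairs, so $|Y_0|\geq\beta n/2$. Note that
\[
(\epsilon/2)^{16m^2}\geq2^{-352M^3}.
\]
Hence Proposition~\ref{prop:good} gives a set $Y\subseteq Y_0$ that is $\epsilon$-good for $F$, with
\[
|Y|\geq2^{-352M^3}\beta n/2.
\]

At least $\beta n|Y|/2$ pairs $(x,y)\in S\times Y$ have $F(xy)\neq0$. The elements $x$ with $F_Y(x)=0$ account for at most $\epsilon n|Y|\leq\beta n|Y|/4$ of these pairs. So $F_Y(x)\neq0$ for at least $\beta n/4$ elements $x\in S$. It follows that there is $X_0\subseteq S$, with $|X_0|\geq\beta n/8$, on which $F_Y$ is either always positive or always negative.

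Now apply Proposition~\ref{prop:good} to the function $\check F$ and the set $X_0^{-1}$. This gives $X\subseteq X_0$ such that $X^{-1}$ is $\epsilon$-good for $\check F$ and
\[
|X|\geq2^{-352M^3}\beta n/8.
\]
By the choice of $N$, both $X$ and $Y$ have at least two elements.

Put
\[
w=\E_{y\in Y}\pi(y)v,\qquad w'=\E_{x\in X}\pi(x^{-1})u.
\]
By \eqref{eq:round}, the numbers $\langle\pi(x)w,u\rangle$ with $x\in X$ all have the same sign and have absolute value at least $1/2$. Therefore
\[
\|w\|\|w'\|\geq|\langle w,w'\rangle|=\bigl|\E_{x\in X}\langle\pi(x)w,u\rangle\bigr|\geq\frac12.
\]
So $\|w\|^2\geq1/2$ or $\|w'\|^2\geq1/2$.

Since $S$ is separated and $Y\subseteq gS$, the cosets $yH$ with $y\in Y$ are distinct. Thus in the first case Lemma~\ref{lem:split} applies to $F$ and $Y$. Likewise, the cosets $x^{-1}K$ with $x\in X$ are distinct. Thus in the second case the lemma applies to $\check F$ and $X^{-1}$, with $u$ and $v$ exchanged. In both cases $F$ splits.
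\end{proof}

\subsection{Proof of Theorem~\ref{thm:stable}}

We build a binary tree. Each vertex carries an integer-valued function and parameters $(m,\eta)$ for which that function is approximable. The root carries $F$ and $(M,2^{-15M})$.

If the function at a vertex has no separated set with at least $N$ elements, then the vertex is a leaf. Otherwise we apply Proposition~\ref{prop:split}. The \emph{first child} carries $F_1$ and the \emph{second child} carries $F_2$, with the parameters of Definition~\ref{def:split}.

We must check that the proposition always applies, that is, that $m\leq M$ and $\eta\leq\beta$ at every vertex. Consider a path from the root along which the construction has been carried out. By (2), each step lowers $m^2$ by at least $1/16$. So $m\leq M$ along the path, and the path has at most $16M^2$ steps. By (3), at most $4M$ of these steps lead to a second child.

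Each step adds $3M\epsilon$ to $\eta$, and only a step to a second child doubles $\eta$. Hence at the end of the path
\[
\eta\leq2^{4M}\bigl(2^{-15M}+48M^3\epsilon\bigr)\leq2^{4M}\cdot2\cdot2^{-15M}\leq\beta,
\]
where we used $48M^3\leq2^{6M}$. By induction on the depth, the tree is well defined and finite.

The function $F$ is the sum of the functions at the leaves. By (2), the values of $m^2$ at the leaves are each at least $1/16$, and their sum is at most $M^2$. So there are at most $16M^2$ leaves.

The function at a leaf is bounded by $2M$. By Proposition~\ref{prop:separated}, its length is at most $6MN^2$. Therefore
\[
\ell(F)\leq96M^3\cdot2^{740M^3}\leq2^{750M^3}.
\]

If $F$ has finite support, then by (4) so does every function in the tree. In that case Proposition~\ref{prop:separated} uses only finite subgroups. \qed

\section{Applications}\label{sec:apps}

\subsection{Idempotent measures}

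By Example~\ref{ex:abelian}, Theorem~\ref{thm:main} contains the following form of Cohen's theorem. It improves the bounds of \cite{gs} and \cite{san20}.

\begin{cor}
Let $\mu$ be a finite measure on a locally compact abelian group, with $\mu*\mu=\mu$ and $\|\mu\|\leq M$, where $M\geq1$. Then $\hat\mu$ is a signed sum of at most $2^{750M^3}$ indicator functions of open cosets in the dual group.
\end{cor}

\subsection{Littlewood's problem in groups}

For a finite set $A\subseteq\Z$, Konyagin \cite{konyagin} and McGehee, Pigno and Smith \cite{mps} proved Littlewood's conjecture that $\|1_A\|_{B(\Z)}\geq c\log|A|$. We obtain a power of the logarithm in every torsion-free group.

\begin{cor}
Let $A$ be a finite non-empty subset of a discrete group $G$, and let $M=\|1_A\|_{B(G)}$. Then there are a finite subgroup $H\leq G$ and an element $g\in G$ such that
\[
|A\cap gH|\geq2^{-750M^3}|A|.
\]
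In particular, if $G$ is torsion-free, then
\[
\|1_A\|_{B(G)}\geq\Bigl(\frac{\log_2|A|}{750}\Bigr)^{1/3}.
\]
\end{cor}

\begin{proof}
We have $M\geq\|1_A\|_\infty=1$. Apply Theorem~\ref{thm:main} and sum the resulting identity over $A$. This gives $|A|\leq\sum_{i\leq L}|A\cap g_iH_i|$, where the $H_i$ are finite. In a torsion-free group they are trivial.
\end{proof}

\subsection{Coset decision trees}

A \emph{coset decision tree} computes a function on $G$ by asking a sequence of questions of the form ``is $x\in gH$?''. Sanders \cite{san21} showed that a Boolean function of norm at most $M$ on a finite group has such a tree with $\exp\exp\exp(O(M^2))$ leaves. Querying each coset in Theorem~\ref{thm:main} removes one exponential, and it works in any group.

\begin{cor}
If $M\geq1$ and $F\colon G\to\{0,1\}$ satisfies $\|F\|_{B(G)}\leq M$, then $F$ is computed by a coset decision tree of depth at most $2^{750M^3}$.
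\end{cor}

\subsection{Sharpness}

Let $A=\{1,\dots,n\}\subseteq\Z$ with $n\geq2$. The norm of $1_A$ is the $L^1$ norm of a Dirichlet kernel, which is $O(\log n)$. Suppose that $1_A$ is a signed sum of indicator functions of cosets. The infinite cosets contribute a periodic function of finite support, and such a function vanishes. So at least $n$ singletons occur, and $\ell(1_A)\geq n$.

Hence no bound better than $2^{cM}$ is possible in Theorem~\ref{thm:main}. Whether $2^{O(M)}$ cosets always suffice is not decided here. Our exponent $3$ comes from Proposition~\ref{prop:good}, which takes $O(M^2)$ steps and loses a factor $2^{O(M)}$ at each of them.

\end{document}
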